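\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{obs}{Observation}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\G{\Gamma}
\def\D{\Delta}
\def\cX{\mathcal{X}}
\def\cA{\mathcal{A}}
\def\hk{\hat{\kappa}}

\title{Remark on non-abelian descent without separation of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

In \cite{kim}, Kim proposed that Grothendieck's section conjecture should do for hyperbolic curves what finiteness of the Tate--Shafarevich group does for elliptic curves: it should make descent stop, and so determine all the rational points. His descent starts by computing an integer $N$ for which the rational points are distinct in $J(\Q)/NJ(\Q)$, where $J$ is the Jacobian. Nearly all the work goes into this separation. It takes Selmer varieties, non-abelian $p$-adic Hodge theory, dimension estimates in Galois cohomology and the zeros of iterated integrals. It also assumes the Bloch--Kato conjecture and two computability hypotheses, [H] and [H$'$].

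The purpose of this note is to show that the points need not be separated. It is enough to choose $N$ so that
\begin{quote}
one rational point in a class mod $N$ $\Rightarrow$ a height bound for that class.
\end{quote}
This can be done unconditionally and in a few paragraphs. Compactness then gives
\begin{quote}
section conjecture $\Rightarrow$ we can decide which classes contain a rational point.
\end{quote}
The result is Kim's theorem with three of its four hypotheses removed.

\medskip
\noindent{\bf Theorem.} {\em There is an algorithm whose input is a smooth projective geometrically connected curve $X/\Q$ of genus $g\geq2$ with a point $b\in X(\Q)$, and which has the following properties. If it halts, its output is $X(\Q)$. It halts if the surjectivity part of the section conjecture holds for $X$.}
\medskip

We quote two deep theorems on abelian varieties, Faltings' isogeny theorem and the isogeny estimate of Masser and W\"ustholz. They serve only to compare a rational point with another one already in hand. Kim's separation statement (\cite{kim}, Observation 1) is bypassed rather than reproved, although separating moduli can be read off from the output.

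The ingredients are known ones. The closest work is that of Alp\"oge and Lawrence \cite{AL}, who combine a Kodaira--Parshin family, Faltings' lemma on traces and the isogeny estimate into an algorithm for $X(\Q)$. We borrow this combination. Their algorithm enumerates Galois representations, abelian varieties and polarizations, and its termination rests on the Hodge, Tate and Fontaine--Mazur conjectures. P\'al \cite{pal} used compactness and the section conjecture to decide whether a curve has any rational point, and similar limit arguments appear in \cite{HS}. Explicit height comparisons for the Kodaira--Parshin construction go back to R\'emond \cite{remond}; the crude ones needed here are proved directly. Our contribution is to join these two lines of argument, which makes the separation unnecessary.

Finally, an unconditional height bound for rational points on curves has been announced by Alp\"oge and an anonymous collaborator, with a reported verification in Lean (see \cite{asiryan}, section 2.1). It would give an algorithm with no conjecture at all. We have not seen that proof, and we neither use it nor can compare it with ours.

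\section{Review of the ingredients}

Let $\G=\mathrm{Gal}(\bar\Q/\Q)$, and let $\D=\hat\pi_1(X_{\bar\Q},b)$ with its $\G$-action. Taking the torsor of paths from $b$ to $x$ defines
$$\hk:X(\Q)\to H^1(\G,\D).$$
The section conjecture says that $\hk$ is bijective. For $N\geq 1$, the projection $\D\to\D^{ab}/N=J[N]$ turns $\hk$ into a map
$$\delta_N:X(\Q)\to H^1(\G,J[N]),$$
which sends $x$ to the Kummer class of $[x-b]$. Thus $\delta_N(x)=\delta_N(y)$ exactly when $[x-y]\in NJ(\Q)$.

We use Hermite's theorem in its effective form: the number fields of bounded degree unramified outside a given finite set of primes are finite in number and can be listed.

Let $B/\Q$ be an abelian variety of dimension $d$, and let $\omega_B$ generate the invariant $d$-forms on its N\'eron model over $\Z$. Put
$$\|\omega\|^2=2^{-d}\int_{B(\C)}|\omega\wedge\bar\omega|,\qquad h(B)=-\log\|\omega_B\|.$$
For $\omega=f\,dt_1\wedge\cdots\wedge dt_d$ in local coordinates, $\|\omega\|^2$ is computed by integrating $|f|^2$ against Lebesgue measure. The number $h(B)$ is the Faltings height over $\Q$, and it is at least the stable height. The two theorems mentioned above are these.

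\begin{quote}
(F) \cite[\S5]{faltings}. Two abelian varieties over $\Q$ are $\Q$-isogenous if the representations of $\G$ on their $2$-adic Tate modules have the same trace.
\end{quote}
\begin{quote}
(MW) \cite{MW}, in the explicit form of \cite[Th\'eor\`eme 1.4]{GR}. If $B'$ is $\Q$-isogenous to $B$ and $h(B)\leq\eta$, there is a $\Q$-isogeny $B\to B'$ of degree at most
$$D(\eta)=\big((14d)^{64d^2}\max(\eta,1)^2\big)^{1024d^3}.$$
\end{quote}

We also need the Kodaira--Parshin construction (\cite{parshin}; see \cite[\S7]{LV}). The connected $S_3$-covers of $X$ branched at exactly one point form a smooth projective family of curves over a finite \'etale cover $X'\to X$, all defined over $\Q$. The family is not isotrivial on any component, because a fixed curve has only finitely many non-constant maps to $X$. Its Hodge line bundle therefore has positive degree, by Torelli's theorem and the ampleness of that bundle on the moduli space of principally polarized abelian varieties.

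The Weil restriction of the relative Jacobian along $X'\to X$ is then a projective abelian scheme over $X$ whose Hodge line bundle has positive degree. Passing to a power of this abelian scheme, we make the degree at least $2g$, so that the bundle is generated by two sections. After spreading out, we have:
\begin{itemize}
\item an even integer $s>0$, a smooth projective model $\cX$ of $X$ over $\Z[1/s]$, and a projective abelian scheme $\cA\to\cX$, of relative dimension $d$ say;
\item a closed embedding of the total space $A=\cA_\Q$ in some $\PP^r_\Q$;
\item two sections $\alpha_0,\alpha_1$ of $\Omega^d_{A/X}$, not both zero on any fibre, such that $\phi=(\alpha_0:\alpha_1):X\to\PP^1$ is non-constant.
\end{itemize}
Any data of this kind will do. They are specified on affine charts by finitely many polynomials, and the required properties can be checked by elimination theory. (Connectedness of the fibres need only be checked over $b$.) Since such data exist, an exhaustive search finds some, as in \cite{AL}. We fix them from now on.

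For $x\in X(\Q)$, write $\phi(x)=(u:v)$ with coprime integers $u,v$, and set $H(x)=\max(|u|,|v|)$. As $\phi$ is finite, each set
$$X(\Q)_n=\{x\in X(\Q): H(x)\leq n\}$$
is finite and can be listed. As $\cX$ is proper, $x$ extends over $\Z[1/s]$, so the fibre $A_x$ has good reduction away from $s$.

\section{Starting the descent}

No conjecture is used in this section.

We first choose $N$. List the Galois number fields of degree at most $2^{8d^2}$ that are unramified away from $s$. By Chebotarev's theorem, we can find by trial a finite set $T$ of primes not dividing $s$ whose Frobenius conjugacy classes cover the Galois group of each of these fields. Let
$$N=\prod_{q\in T}\#J(\F_q),$$
which is computed by counting points on the reductions of $\cX$. We claim that
\begin{equation}\label{isog}
\delta_N(x)=\delta_N(y)\quad\Longrightarrow\quad A_x\text{ and }A_y\text{ are $\Q$-isogenous.}
\end{equation}
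Indeed, $[x-y]\in NJ(\Q)$ reduces to zero in $J(\F_q)$ for every $q\in T$. A curve of positive genus embeds in its Jacobian, so $x\equiv y \pmod q$. Hence $A_x$ and $A_y$ have the same reduction at $q$.

The rest is Faltings' argument with traces. Let
$$R\subset\mathrm{End}(T_2A_x)\times\mathrm{End}(T_2A_y)$$
be the $\Z_2$-span of the image of $\G$. It is an algebra, free of rank at most $8d^2$. The homomorphism $\G\to(R/2R)^\times$ is unramified away from $s$, and its image has order at most $2^{8d^2}$. So the Frobenius elements above $T$ span $R/2R$, and by Nakayama's lemma they span $R$. The two traces agree on these elements, hence on $R$, and (F) gives (\ref{isog}).

\medskip
Next we compute a constant $C$ such that
\begin{equation}\label{lower}
H(x)\leq C e^{h(A_x)}\qquad\text{for all }x\in X(\Q).
\end{equation}
On each of the $r+1$ standard affine charts of $\PP^r$, with coordinates $t_1,\dots,t_r$, write each $\alpha_i$ as the restriction of a form
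$$\sum_{|I|=d}P_I(t)\,dt_I$$
with polynomial coefficients. After multiplying $\alpha_0$ and $\alpha_1$ by the same integer, all these polynomials lie in $\Z[t]$. Let $\Lambda$ be the sum of the absolute values of all their coefficients. Given $x$, write $\alpha_i|_{A_x}=a_i\omega_{A_x}$ with $a_i\in\Q$, so that $\phi(x)=(a_0:a_1)$.

The $a_i$ are integers. To see this, let $p$ be any prime, and let $\mathcal O$ be the local ring of the N\'eron model of $A_x$ at a generic point of its fibre over $p$. This is a discrete valuation ring with fraction field $\Q(A_x)$, so in one of the charts all the $t_k$ lie in $\mathcal O$. Then $\alpha_i|_{A_x}\in\Omega^d_{\mathcal O/\Z}=\mathcal O\,\omega_{A_x}$, and $a_i$ is integral at $p$.

On the other hand, $A_x(\C)$ is covered by the closed unit polydiscs of the charts. Let $\nu$ be the degree of $A_x$ in $\PP^r$, which does not depend on $x$. By B\'ezout's theorem, each fibre of a coordinate projection $t_I$ from $A_x(\C)$ to $\C^d$ has at most $\nu$ isolated points. So the squared norm of $dt_I$, over the part of $A_x(\C)$ in the unit polydisc, is at most $\nu\pi^d$. The triangle inequality gives
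$$|a_i|\,\|\omega_{A_x}\|\leq C:=\Lambda\sqrt{\nu\pi^d}.$$
Since $H(x)\leq\max(|a_0|,|a_1|)$, this proves (\ref{lower}).

\medskip
Lastly, given $y\in X(\Q)$, we compute an upper bound for the height of $B=A_y$. Choose affine coordinates $t=(t_1,\dots,t_d)$, $u=(u_1,\dots,u_{r-d})$ over $\Q$, centred at the origin of $B$, in which the tangent space of $B$ is $u=0$. Near the origin, $B$ is defined by equations
$$u_k=F_k(t,u),\qquad 1\leq k\leq r-d,$$
where the polynomials $F_k$ have no terms of degree less than $2$. Dividing all coordinates by a suitable integer makes their coefficients integral. The $\Z$-scheme $u=F(t,u)$ is then \'etale over $t$-space on a connected open neighbourhood $U$ of the zero section, and $U_\Q$ is open in $B$. By the N\'eron mapping property,
$$\omega_B=f\,dt_1\wedge\cdots\wedge dt_d$$
with $f$ regular on $U$. Thus $f(0)$ is an integer, and it is non-zero because $\omega_B$ has no zeros on $B$.

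Choose $L\geq1$ bounding, for every $k$, the sum of $\text{degree}\times|\text{coefficient}|$ over the monomials of $F_k$, and put $\rho=1/(2L)$. In the maximum norm, for $|t|,|u|\leq\rho$ we have
$$|F_k|\leq\rho/2,\qquad \sum_l|\partial F_k/\partial u_l|\leq 1/2.$$
So $u\mapsto F(t,u)$ is a contraction, and its fixed point $u(t)$ is holomorphic for $|t|<\rho$. The graph of $u(t)$ lies in $B(\C)$ near the origin, hence everywhere. Integrating over this graph and applying the mean value inequality, we get $\|\omega_B\|^2\geq(\pi\rho^2)^d|f(0)|^2\geq\rho^{2d}$. That is,
\begin{equation}\label{upper}
h(A_y)\leq\eta(y):=d\log(2L).
\end{equation}

\medskip
Now suppose that $\delta_N(x)=\delta_N(y)$. By (\ref{isog}), (\ref{upper}) and (MW), there is a $\Q$-isogeny $\psi:A_y\to A_x$ of degree at most $D(\eta(y))$. It extends to the N\'eron models, so $\psi^*\omega_{A_x}$ is a non-zero integer multiple of $\omega_{A_y}$. Therefore
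$$\|\omega_{A_y}\|^2\leq\|\psi^*\omega_{A_x}\|^2=\deg\psi\cdot\|\omega_{A_x}\|^2,$$
and (\ref{lower}) yields $H(x)\leq Ce^{\eta(y)}\sqrt{D(\eta(y))}$. We have proved the following.

\begin{obs}
One can compute an integer $N$, and from any given $y\in X(\Q)$ an integer $c(y)$, such that every $x\in X(\Q)$ with $\delta_N(x)=\delta_N(y)$ satisfies $H(x)\leq c(y)$.
\end{obs}

\section{Pro-finite descent and why it stops}

We use the same finite quotients of $\D$ as Kim, who takes them from a letter of Deligne. Write $K_i$ for the intersection of the open subgroups of index at most $i$, and $\D(i)=\D/K_i$. Then $\D=\varprojlim\D(i)$, and no prime greater than $i$ divides the order of $\D(i)$. Let $\G_i$ be the largest quotient of $\G$ unramified at all primes greater than $i$. Fix any $N\geq1$ and any $n_0\geq\max(s,N)$. For $i\geq n_0$, the group $J[N]$ is a quotient of $\D(i)$.

The subgroup $K_i\rtimes\G$ of $\D\rtimes\G=\hat\pi_1(X,b)$ defines an \'etale cover $X_i\to X$ over $\Q$ with a rational point above $b$. Its geometric deck group is the $\G$-group $\D(i)$. Its fibre over $x\in X(\Q)$ is the torsor representing the image of $\hk(x)$ in $H^1(\G,\D(i))$.

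For $i\geq n_0$, these fibres are unramified at every prime $q>i$. Indeed, $\cX$ is smooth and proper at $q$, and $\D(i)$ has order prime to $q$. By Grothendieck's specialization theorem \cite[X, 2.1 and 3.9]{SGA1}, the geometric cover comes from a finite \'etale cover of $\cX_W$, where $W=W(\bar\F_q)$. That cover splits over every $W$-point of $\cX$. In particular it splits over $b$, so its generic fibre is the base change of $X_i$, a connected pointed cover having no automorphisms. Hence the action of $\G$ on $\D(i)$, and the cocycles of all rational points with values in $\D(i)$, factor through $\G_i$.

For $m\geq n_0$, let $Z_m$ be the set of continuous cocycles $\G\to\D(m)$ whose projection to $\D(i)$ factors through $\G_i$ for every $n_0\leq i\leq m$. Such a cocycle, together with the action, is a homomorphism
\begin{equation}\label{hom}
\G_m\to\D(m)\rtimes\mathrm{Aut}\,\D(m),
\end{equation}
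so $Z_m$ is finite by Hermite's theorem. Projection maps $Z_{m+1}$ to $Z_m$. If $\Sigma_m$ denotes the image of $Z_m$ in $H^1(\G,J[N])$, we have
$$\delta_N(X(\Q)_n)\subset\delta_N(X(\Q)_{n+1})\subset\cdots\subset\delta_N(X(\Q))\subset\cdots\subset\Sigma_{m+1}\subset\Sigma_m.$$

\begin{obs}
If $\hk$ is surjective, then
$$\delta_N(X(\Q)_n)=\Sigma_m$$
for all sufficiently large $n$ and $m$. Whenever this equality holds, whether or not $\hk$ is surjective, every rational point has the same image under $\delta_N$ as some point of $X(\Q)_n$.
\end{obs}

{\em Proof.} Suppose that $\xi$ lies in every $\Sigma_m$. Its preimages in the $Z_m$ form an inverse system of non-empty finite sets. An element of the limit is a continuous cocycle $\G\to\D$, whose class is $\hk(x)$ for some $x$. So $\xi=\delta_N(x)$, and
$$\bigcap_m\Sigma_m=\delta_N(X(\Q))=\bigcup_n\delta_N(X(\Q)_n).$$
Both chains lie in the finite set $\Sigma_{n_0}$, so both stabilize. The second assertion follows from the displayed inclusions. $\Box$
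\medskip

When $\delta_N$ is injective, this is the termination statement of \cite[Observation 2]{kim}, with the lifts to the sets $H^1(\G_i,\D(i))$ understood to be compatible. Kim does not specify compatibility. His proof passes through a bijection $H^1(\G,\D)\simeq H^1(\G_i,\D(i))$ for large $i$, which would make it automatic. We do not see how to justify that bijection, since the permitted ramification grows with $i$. We have therefore put compatibility into the definition, and we claim nothing about unrelated lifts. The Theorem is unaffected by this choice.

The equality in Observation 2 can be tested in finite time. The abstract group $\D(m)$ is computed from the presentation of a surface group, by listing its actions on at most $m$ letters. Search through the covers of $X$ over $\Q$ with a rational point above $b$, until one appears that is \'etale, geometrically connected and geometrically Galois with this group. It must be $X_m$, because the kernel of any continuous surjection $\D\to\D(m)$ contains $K_m$ and has the same index. The equations of $X_m$ give the $\G$-action on $\D(m)$ and the torsor attached to any given rational point. The quotients $\D(i)$ and $J[N]=\D(m)^{ab}/N$ are obtained by finite group theory. Finally, Hermite's theorem supplies one Galois number field through whose Galois group all the homomorphisms (\ref{hom}) factor. Listing $Z_m$ and comparing classes are then finite computations in that group.

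\medskip
{\em Proof of the Theorem.} Compute $N$ as in Observation 1. For $m=n_0,n_0+1,\dots$, test whether $\delta_N(X(\Q)_m)=\Sigma_m$. At the first success, compute
$$c=\max\{c(y):y\in X(\Q)_m\}$$
and output $X(\Q)_c$. By Observation 2, every rational point is then in the class of some $y\in X(\Q)_m$, so by Observation 1 the output is $X(\Q)$. If $\hk$ is surjective, Observation 2 also shows that the test eventually succeeds. $\Box$

\end{document}
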